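# Exotic spheres of positive sectional curvature in every dimension 4m−1 ≥ 7

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $m\ge2$ we construct exotic spheres of dimension $4m-1$ with strictly positive sectional curvature. They include every homotopy $(4m-1)$-sphere whose order has no prime factor $\le 2m+1$. In particular, in arbitrarily high dimensions there are closed simply connected positively curved manifolds that are not diffeomorphic to a rank one symmetric space.

## 1. Introduction

We address two long-standing questions (see the survey [Z]).

1. Do exotic spheres of positive, or even nonnegative, sectional curvature exist in arbitrarily high dimensions?
2. Is every closed simply connected positively curved manifold of large dimension diffeomorphic to a rank one symmetric space?

### Previous results

Gromoll and Meyer (1974) found an exotic 7-sphere with $\sec\ge0$. Grove and Ziller (2000) extended this to all Milnor spheres, and Goette, Kerin and Shankar (2020) to all exotic 7-spheres. On the Gromoll–Meyer sphere, Wilhelm (2001) and Eschenburg–Kerin (2008) obtained $\sec>0$ almost everywhere, and a 2008 preprint of Petersen and Wilhelm asserts $\sec>0$ everywhere.

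I also recall 2026 preprints announcing $\sec>0$ on all homotopy 7-spheres (He, Liu and Yau), and on the exotic 8-sphere and the 10-spheres of order three (Galaz-García). I cannot check these attributions or their status. I treat the results as prior work, but no proof below depends on them.

In high dimensions, Wraith (1997) obtained positive *Ricci* curvature on homotopy spheres that bound parallelizable manifolds. Hitchin (1974) showed that some exotic spheres do not even admit positive scalar curvature. To my knowledge:

- no exotic sphere of dimension above 10 was known to admit $\sec\ge0$;
- above dimension 24, the only closed simply connected manifolds known to admit $\sec>0$ were $S^n$, $\mathbb{CP}^n$ and $\mathbb{HP}^n$.

### New results

Let $\Theta_n$ be the group of oriented homotopy $n$-spheres.

**Theorem A.** *Let $m\ge2$ and $n=4m-1$. Every element of $\Theta_n$ whose order has no prime factor $\le 2m+1$ admits a metric with $\sec>0$. These elements include at least $2m-1$ pairwise non-diffeomorphic exotic spheres.*

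So the answer to Question 1 is yes, and the answer to Question 2 is no. The theorem is new for all $m\ge3$. For example, it gives a subgroup of order 8191 in $\Theta_{27}$. In dimension 11 the construction yields 496 of the 992 homotopy spheres. I do not settle the small-prime part of $\Theta_{4m-1}$ in general.

Throughout, $G=S^3$ is the group of unit quaternions. The geometric input is the following.

**Theorem B.** *Let $\mathbb V$ be an orthogonal representation of $G$ of dimension $n\ge3$. Let $a:S(\mathbb V)\to G$ be smooth and invariant, meaning $a(gz)=a(z)$. Put $\sigma_a(z)=a(z)z$. Then the twisted sphere $\Sigma_a=D^n\cup_{\sigma_a}D^n$ admits a metric with $\sec>0$.*

### Origin of the method

The key idea of Durán and Püttmann [DP] is to use one space with two fibrations by 3-spheres, one over the standard sphere and one over an exotic sphere. The two kinds of fibre coincide over the poles, and geometry is transferred from one base to the other. Durán–Püttmann–Rigas and Sperança developed this idea for other principal bundles.

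The curvature strategy in §3 uses thin fibres of concave radius on one cap, and a warped product estimate for horizontal planes elsewhere. I credit this strategy to the 2026 work as I recall it, and I prove it in full in the form needed.

The new step is to let the first fibration be non-principal, with structure group $SO(4)$. This permits twisting maps that are invariant rather than conjugation-equivariant. We construct such maps in all dimensions $4m-1$ (§4) and prove that the resulting spheres are exotic (§§5–6).

## 2. The two fibrations

Invariance of $a$ gives $\sigma_a^j=\sigma_{a^j}$ for all $j\in\mathbb Z$, where $a^j$ is the pointwise power. In particular, $\sigma_a$ is a diffeomorphism.

Write $B=S(\mathbb R\oplus\mathbb V)$ in polar coordinates $(s,z)\in[0,L]\times S(\mathbb V)$, with $L$ to be chosen later. Let $B_0=\{s<L\}$ and $B_1=\{s>0\}$. Glue $B_0\times\mathbb H$ to $B_1\times\mathbb H$ by
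$$(s,z,q)\longmapsto (s,z,q\,a(z)^{-1}).$$
This defines a Euclidean vector bundle $E\to B$ of rank four. Let $P$ be its unit sphere bundle.

The formula
$$g\star(s,z,q)=(s,gz,gq)$$
is compatible with the gluing and defines a free action on $P$. In each chart, $(s,z,q)\mapsto(s,q^{-1}z)$ identifies the quotient with $B_i$. The transition map between the quotient charts is $(s,z)\mapsto(s,a(z)z)$. Hence
$$P/G\cong\Sigma_a. \tag{1}$$

By O'Neill's formula, Theorem B follows once we find an invariant metric on $P$ for which all planes orthogonal to the $\star$-orbits have positive curvature.

## 3. Proof of Theorem B

A metric $g_B$, a metric connection on $E$ and a positive function $r$ on $B$ determine a metric
$$g_r=g_B\oplus r^2g_{S^3}$$
on $P$. The splitting is given by the connection, and $g_{S^3}$ is the unit round metric on the fibres. If all three data are $G$-invariant, so is $g_r$.

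### 3.1. Thin fibres of concave radius

**Lemma 1.** *Let $C$ be a compact manifold with boundary, of constant curvature 1, carrying a Euclidean rank four bundle with a metric connection. There are constants $\Lambda,r_0>0$, depending only on these data, such that $g_r$ has $\sec>0$ whenever*
$$0<r\le r_0,\qquad |dr|\le r,\qquad \operatorname{Hess}r\le-\Lambda r^3g_C .$$

*Proof.* Put $f=\log r$, so $|df|\le1$, and assume $r\le1$. All implied constants below are independent of the function $r$.

Let $X,Y,Z,Z'$ be basic horizontal fields and $U,V,W$ vertical fields for the projection to $C$. In estimates they have unit length at the point considered.

The field $\Omega(X,Y)=[X,Y]^{\rm vert}$ does not depend on $r$. It is a Killing field on each fibre, because the connection is metric. The vertical field
$$\Omega'(Z,X,Y)=[Z,\Omega(X,Y)]-\Omega(\nabla^C_ZX,Y)-\Omega(X,\nabla^C_ZY)$$
is also tensorial and independent of $r$. Both fields have $g_r$-length $O(r)$.

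O'Neill's tensors are
$$A_XY=\tfrac12\Omega(X,Y),\qquad T_UV=-\langle U,V\rangle\nabla f,\qquad T_UX=X(f)U.$$
Thus $A=O(r)$ and $T=O(1)$. Differentiating with the Levi-Civita connection $D$ gives
$$
\begin{aligned}
\langle (D_XT)_UV,Y\rangle&=-\langle U,V\rangle\operatorname{Hess}f(X,Y),\\
\langle (D_WT)_UV,X\rangle&=\langle U,V\rangle\langle A_{\nabla f}X,W\rangle=O(r),\\
\langle (D_ZA)_XY,U\rangle&=\tfrac12\langle\Omega'(Z,X,Y),U\rangle+Z(f)\langle A_XY,U\rangle=O(r),\\
\langle (D_UA)_XY,V\rangle&=\tau(X,Y,U,V)+O(r^2).
\end{aligned}
$$
Here $\tau(X,Y,U,V)=\frac12\langle\nabla^{\rm fibre}_U\Omega(X,Y),V\rangle$, and the last error term is quadratic in $A$. The tensor $\tau$ is $O(1)$. It is skew in $X,Y$, and by the Killing equation it is skew in $U,V$.

We insert these into O'Neill's curvature equations [B, Theorem 9.28], with the convention that $R(e,e',e,e')$ is the sectional curvature of an orthonormal pair. The mixed equation is
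$$R(X,U,Y,V)=\langle (D_XT)_UV,Y\rangle-\langle T_UX,T_VY\rangle+\langle (D_UA)_XY,V\rangle+\langle A_XU,A_YV\rangle .$$
Since $\operatorname{Hess}f+df^2=r^{-1}\operatorname{Hess}r$, it becomes
$$R(X,U,Y,V)=-r^{-1}\operatorname{Hess}r(X,Y)\langle U,V\rangle+\tau(X,Y,U,V)+O(r^2).$$
The other equations give
$$
\begin{aligned}
R(X,Y,Z,Z')&=R^C(X,Y,Z,Z')+O(r^2),& R(X,Y,Z,U)&=O(r),\\
R(X,Y,U,V)&=O(1),& R(U,V,W,X)&=O(r).
\end{aligned}
$$
By the Gauss equation, $R$ restricted to vertical bivectors is $r^{-2}-|df|^2$ times the inner product.

Now take any two independent vectors $X+U$ and $Y+V$. Their wedge product is $\omega=\omega_0+\omega_1+\omega_2$, where
$$\omega_0=X\wedge Y,\qquad \omega_1=X\wedge V-Y\wedge U,\qquad \omega_2=U\wedge V.$$
By its two skew symmetries, $\tau$ contributes exactly $2\tau(X,Y,U,V)$ to $R(\omega_1,\omega_1)$. This is $O(|\omega_0||\omega_2|)$.

Put $x=|\omega_0|$, $y=r|\omega_1|$ and $z=|\omega_2|/r$. For a constant $K\ge1$ independent of $r$ and $\Lambda$, we obtain
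$$R(\omega,\omega)\ge(1-Kr^2)x^2+(\Lambda-K)y^2+(1-r^2)z^2-Kxy-Kr\,xz-Kr\,yz .$$
Take $\Lambda=K+K^2$. At $r=0$ this quadratic form in $(x,y,z)$ is $x^2-Kxy+K^2y^2+z^2$, which is positive definite. It therefore remains positive definite for $r\le r_0$, for some $r_0>0$. ∎

### 3.2. The region where the connection is trivial

Choose $c>0$ such that $|\xi z|\le c|\xi||z|$ for all $\xi\in\operatorname{Im}\mathbb H=\operatorname{Lie}G$ and $z\in\mathbb V$. Write $t_+=\max(t,0)$.

**Lemma 2.** *Consider the metric $ds^2+F(s)^2g_{S(\mathbb V)}+r(s)^2g_{S^3}$. Suppose that $|r'|\le1$ and*
$$-\frac{F''}{F}>c^2F^2\frac{(r'')_+}{r^3},\qquad \frac{1-F'^2}{F^2}>2c^2F\frac{(F'r')_+}{r^3}. \tag{2}$$
*Then every plane orthogonal to a $\star$-orbit has positive curvature.*

*Proof.* Consider a vector $\lambda\partial_s+X+U$ at $(s,z,q)$, with $X$ tangent to $S(\mathbb V)$ and $U$ tangent to $S^3$. It is orthogonal to the orbit exactly when
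$$\langle X,\xi z\rangle+\langle U,\xi q\rangle=0\quad\text{for all }\xi.$$
In the given metric, $|\xi z|\le cF|\xi|$ and $|\xi q|=r|\xi|$. The vectors $\xi q$ fill out $T_qS^3$. So the condition says that $U=\Phi X$ for a linear map $\Phi$ with $\|\Phi\|\le cF/r$.

A plane of such vectors has a basis $\lambda\partial_s+X+\Phi X$, $\;Y+\Phi Y$ with $|Y|=1$, $X\perp Y$ and $(\lambda,X)\ne0$. The curvature operator of a doubly warped product of round spheres is diagonal. The unnormalized curvature of this pair is therefore
$$
\begin{aligned}
&\lambda^2\Big(-\frac{F''}F-\frac{r''}r|\Phi Y|^2\Big)+\frac{1-F'^2}{F^2}|X|^2\\
&\qquad-\frac{F'r'}{Fr}\big(|X|^2|\Phi Y|^2+|\Phi X|^2\big)+\frac{1-r'^2}{r^2}|\Phi X\wedge\Phi Y|^2 .
\end{aligned}
$$
The last term is nonnegative. The sum of the others is positive, by (2) and the bound on $\Phi$. ∎

### 3.3. A global metric

The order of the following choices matters.

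**Step 1: the connection.** Put $\rho=L-s$, and give the cap $C=\{\rho\le\pi/3\}$ the metric $d\rho^2+\sin^2\!\rho\;g_{S(\mathbb V)}$. The trivial connections $\nabla^0,\nabla^1$ of the two charts of $E$ are metric and $G$-invariant. Set
$$\nabla=(1-\beta(\rho))\nabla^0+\beta(\rho)\nabla^1,$$
where $\beta$ is smooth, equals 1 near $0$, and vanishes for $\rho\ge\pi/4$.

The data over $C$ do not depend on $L$. Let $\Lambda,r_0$ be their constants from Lemma 1. Put $b=16\Lambda$, and choose $0<\delta\le\frac12$ with
$$2c^2b\,\delta<\tfrac34 .$$

**Step 2: the base.** Let $s_1=\delta\arccos\delta$, so that $s_1>\delta$. On $[0,s_1]$ put $F=\delta\sin(s/\delta)$. Then $F'(s_1)=\delta$. Set
$$s_2=s_1+2(1-F(s_1))/\delta,\qquad L=s_2+\pi/2,$$
and put $F=\sin(L-s)$ on $[s_2,L]$.

On $[s_1,s_2]$ choose $F'$ to have negative derivative, to match the two given pieces smoothly, and to have mean value $\delta/2$. This is possible because the first two conditions are convex and allow mean values arbitrarily close to $0$ and to $\delta$. The mean value condition gives $F(s_2)=1$.

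Then $g_B=ds^2+F^2g_{S(\mathbb V)}$ is a smooth invariant metric on $B$ that extends the metric on $C$. Moreover, $F''<0$ on $(0,L)$.

**Step 3: the shape of the radius.** Choose a smooth function $\chi$ with $\chi(t)=t$ near $0$, $\chi=1$ on $[1,\infty)$, and $0\le\chi'\le2$. Choose a smooth $\psi:[0,L]\to[0,b]$ such that

- $\psi=b\chi(s/\delta)$ on $[0,s_2]$;
- $\psi'\le0$ on $[s_2,L]$;
- $\psi=b\sin(L-s)$ on $[L-\pi/3,L]$.

We claim that on $(0,L)$,
$$-\frac{F''}F>c^2F^2(\psi')_+,\qquad \frac{1-F'^2}{F^2}>2c^2F(F')_+\psi. \tag{3}$$

On $(0,s_1]$, both left sides equal $\delta^{-2}$, and both right sides are at most $2c^2b\delta<\frac34$.

On $[s_1,s_2]$, we have $\psi'=0$, which gives the first inequality. In the second, the left side is at least $\frac34$ and the right side is at most $2c^2b\delta$.

On $[s_2,L)$, both left sides equal 1 and both right sides vanish. This proves (3).

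Let $\phi(s)=\int_0^s\psi\ge0$. It is a multiple of $s^2$ near $s=0$, and it equals $\text{const}+b\cos\rho$ on $C$. So $\phi$ is smooth on $B$, and on $C$
$$\operatorname{Hess}\phi=-b\cos\rho\;g_B\le-8\Lambda g_B.$$

**Step 4: the size of the radius.** Put $r=\varepsilon+\varepsilon^3\phi$. For sufficiently small $\varepsilon>0$,
$$\varepsilon\le r\le2\varepsilon\le\min(r_0,1),\qquad |dr|\le r .$$

We check the curvature of the smooth invariant metric $g_r$ in three regions.

- Over $C$ we have $\operatorname{Hess}r\le-8\Lambda\varepsilon^3g_B\le-\Lambda r^3g_B$. By Lemma 1, all planes have positive curvature.
- Over $0<s\le L-\pi/3$ the connection is $\nabla^0$. Since $r'=\varepsilon^3\psi$ and $r\ge\varepsilon$, (3) implies (2), and Lemma 2 applies.
- Over $s=0$ the $\star$-orbit is the fibre. Its orthogonal complement is tangent to a totally geodesic slice $B_0\times\{q\}$ of the local warped product. The curvature of that slice there is $\delta^{-2}$.

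Thus all planes orthogonal to the orbits have positive curvature. With (1), this proves Theorem B. ∎

## 4. The twisting maps

From now on, let $k=m-1\ge1$ and
$$\mathbb V=\operatorname{Im}\mathbb H\oplus\mathbb H^k,\qquad g(p,w)=(gpg^{-1},gw).$$
Thus $\dim\mathbb V=4m-1$.

We use Serre's theorems [S]. For $i>3$ the group $\pi_i(S^3)$ is finite, and for a prime $\ell$ it has no $\ell$-torsion if $i<2\ell$. The stable stem $\pi_i^s$ has no $\ell$-torsion if $0<i<2\ell-3$.

**Lemma 3.** *There is a smooth invariant map $\alpha:\operatorname{Im}\mathbb H\times S^{4k-1}\to G$, equal to 1 for $|p|\ge1$, such that each map $\alpha(\cdot,w):\operatorname{Im}\mathbb H\cup\{\infty\}\to G$ has degree*
$$N=\prod_{j=1}^{k-1}|\pi_{4j+2}(S^3)|.$$
*No prime larger than $2m-3$ divides $N$.*

*Proof.* The quotient $(\operatorname{Im}\mathbb H\times S^{4k-1})/G$ is a rank three vector bundle over $\mathbb{HP}^{k-1}$. Its Thom space consists of a base point and one cell in each of the dimensions $3,7,\dots,4k-1$. The bottom sphere is a compactified fibre.

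Start with a based map of degree one from this sphere to $G$. The obstruction to extending a map over the cell of dimension $4j+3$ lies in $\pi_{4j+2}(S^3)$. Replacing the map by its pointwise $d$-th power multiplies both the obstruction and the degree by $d$. Taking $d=|\pi_{4j+2}(S^3)|$ at each stage gives a map on the whole Thom space, of degree $N$ on the bottom sphere.

Homotope this map to be constant near the base point and smooth elsewhere. Rescale the fibres so that it equals 1 for $|p|\ge1$, and pull it back to $\operatorname{Im}\mathbb H\times S^{4k-1}$.

Finally, a prime $\ell$ dividing $N$ satisfies $2\ell\le4k-2$, so $\ell\le 2m-3$. ∎

Define $a:\mathbb V\setminus\{0\}\to G$ by
$$a(p,w)=\alpha\big(p/|w|,\,w/|w|\big)\quad(w\neq0),\qquad a(p,w)=1\quad(|p|>|w|).$$
This map is smooth, invariant and constant on rays. The diffeomorphism $\sigma_a$ of $S(\mathbb V)$ preserves orientation, since it is the identity on an open set.

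Composition of gluing maps corresponds to connected sum. Hence $j[\Sigma_a]=[\Sigma_{a^j}]$, and Theorem B gives the following.

**Corollary 4.** *Every element of the cyclic subgroup $\langle\Sigma_a\rangle\subset\Theta_{4m-1}$ admits $\sec>0$.*

It remains to bound the order of $\Sigma_a$ from below. We use Milnor's method of applying the signature theorem to a coboundary.

## 5. A coboundary for $\Sigma_a$

### 5.1. Construction

Let $S^4=(\mathbb R\oplus\operatorname{Im}\mathbb H)\cup\{\infty\}$. Equivariantly, this is the unit sphere of $\mathbb R^2\oplus\operatorname{Im}\mathbb H$. Let $D_\pm$ be the two hemispheres with common boundary $\operatorname{Im}\mathbb H\cup\{\infty\}$.

The manifold $S^4\times\mathbb H^k$ contains $\mathbb R\oplus\mathbb V$ as an open subset. Remove the open ball of radius $\frac12$ about its origin and call the result $\mathcal B$. The hemispheres divide $\mathcal B$ into halves $\mathcal B_\pm$.

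Extended by 1 at $\{\infty\}\times\mathbb H^k$, the map $a$ is smooth on $\mathcal B_+\cap\mathcal B_-$. Glue the bundles $\mathcal B_\pm\times\mathbb H$ by $q\mapsto qa^{-1}$, with $G$ acting as in §2. This gives a Euclidean $G$-vector bundle $\mathcal E\to\mathcal B$ whose restriction to $\partial\mathcal B$ is $E$.

Define
$$\widetilde Z=\{(\eta,w,e):(\eta,w)\in\mathcal B,\ e\in\mathcal E_{(\eta,w)},\ |w|^2+|e|^2=1\},\qquad Z=\widetilde Z/G .$$
The space $\widetilde Z$ is a compact regular level set. The action on it is free, since $(w,e)\ne0$. So $Z$ is a smooth compact manifold of dimension $4m$.

Over $\partial\mathcal B$ we have $|w|\le\frac12$, so normalizing $e$ identifies $\partial\widetilde Z$ with $P$. Therefore
$$\partial Z=\Sigma_a .$$

Let $\widehat Z$ be the closed topological manifold obtained by coning off the boundary. For $0<i<4m-1$ we identify $H^i(\widehat Z)$ with $H^i(Z)$.

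### 5.2. Bundles and cohomology

There are two principal $G$-bundles over $Z$. The first is $\widetilde Z\to Z$. The second is trivial over each half of $Z$ and has transition function $a$, which descends to the quotient because it is invariant.

Let $H$ be the rank four bundle associated with the first by left multiplication on $\mathbb H$. Let $\xi$ be the rank four bundle on $Z$ induced by $\mathcal E$. It is associated with the pair of principal bundles through the representation $(g_1,g_2)q=g_1qg_2^{-1}$.

Let $x,y$ be the standard weights of the two copies of $G$. Then $v=x^2$ and $u=y^2$ define integral classes in $H^4(Z)$, namely the negatives of the two second Chern classes. Up to sign, the weights of $H$ are $x,x$, and those of $\xi$ are $x+y,x-y$. In particular, the Euler class of $\xi$ is $\pm(v-u)$.

**Lemma 5.** *The integral cohomology of $\widehat Z$ is free and concentrated in degrees divisible by 4. Its signature is zero. For a suitable orientation,*
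$$u^2=0,\qquad \langle v^{k+1},[\widehat Z]\rangle=\langle v^ku,[\widehat Z]\rangle=N. \tag{4}$$

*Proof.* **Additive structure.** The tautological section $e$ of $\xi$ vanishes transversally along
$$Y=(S^4\times S^{4k-1})/G,$$
which is an $S^4$-bundle over $\mathbb{HP}^{k-1}$ in the interior of $Z$.

Away from $Y$, use the action to make the fibre coordinate $q$ real and positive. This identifies the halves of $Z\setminus Y$ with $\mathcal B_\pm\cap\{|w|<1\}$, glued by $z\mapsto a(z)z$. Since $a$ is constant on rays, coning off the boundary restores the two missing half-balls.

Thus $\widehat Z\setminus Y$ consists of the two contractible spaces $D_\pm\times\{|w|<1\}$, glued by a homeomorphism of $S^3\times\{|w|<1\}$. It therefore has the cohomology of $S^4$.

The Thom isomorphism gives $H^i(\widehat Z,\widehat Z\setminus Y)\cong H^{i-4}(Y)$. By the exact sequence of the pair, $H^*(\widehat Z)$ is free, with Poincaré polynomial
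$$(1+t^4)(1+t^4+\dots+t^{4k}).$$
In particular, $Z$ is orientable and spin, and $H^4$ has rank two.

**Products.** Let $J=\{\eta=\infty\}\cong\mathbb{HP}^k$, and let $\theta\in H^4(\widehat Z)$ be its Poincaré dual. The normal bundle of $J$ is associated with the representation $\mathbb R\oplus\operatorname{Im}\mathbb H$, so it has a nowhere vanishing section. Hence $\theta|_J=0$ and $\theta^2=0$.

A fibre $S^4$ of $Y$ meets $J$ transversally in one point, so $\theta$ evaluates to $\pm1$ on it. The class $u$ evaluates to $\pm N$ on this fibre, because the clutching map there is $\alpha(\cdot,w)$.

The class $v|_J$ generates $H^4(J)$, whereas $u|_J=0$. So the kernel of restriction to $H^4(J)$ has rank one and contains both $u$ and $\theta$. It follows that $u=\pm N\theta$. Therefore $u^2=0$ and $\langle v^ku,[\widehat Z]\rangle=\pm N$. Choose the orientation that makes this sign positive.

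The Poincaré dual of $Y$ is $\pm(v-u)$. The class $v|_Y$ is pulled back from $\mathbb{HP}^{k-1}$, so $v^k|_Y=0$. Hence $(v-u)v^k=0$, which completes (4).

**Signature.** If $m$ is odd, the middle cohomology vanishes. If $m$ is even, it has rank two and contains the nonzero class $v^{m/2-1}u$ of square zero. In both cases the signature is zero. ∎

### 5.3. Pontryagin classes

Let $\mathrm{ad}$ be the adjoint bundle of $\widetilde Z\to Z$. Since $\widetilde Z$ is a regular level set of an invariant function on $\mathcal E$, there is an equivariant isomorphism
$$T\widetilde Z\oplus\mathbb R\cong TS^4\oplus\mathbb H^k\oplus\mathcal E,$$
with pullbacks suppressed. Also $TS^4\oplus\mathbb R\cong\mathbb R^2\oplus\operatorname{Im}\mathbb H$. Passing to the quotient gives
$$TZ\oplus\mathrm{ad}\oplus\mathbb R^2\cong\mathbb R^2\oplus\mathrm{ad}\oplus H^{\oplus k}\oplus\xi .$$
So $TZ$ is stably isomorphic to $H^{\oplus k}\oplus\xi$. Its total Pontryagin class is the restriction to $Z$ of
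$$
\begin{aligned}
\hat p&=(1+x^2)^{2k}\big(1+(x+y)^2\big)\big(1+(x-y)^2\big)\\
&=(1+v)^{2k}\big(1+2(v+u)+(v-u)^2\big)\in H^*(\widehat Z;\mathbb Z).
\end{aligned}\tag{5}
$$
The top component $\hat p_m$ is simply the integral class defined by this formula.

Let $L_m$ be Hirzebruch's polynomial, belonging to the power series $x\coth x$.

**Lemma 6.** $\displaystyle\big\langle L_m(\hat p_1,\dots,\hat p_m),[\widehat Z]\big\rangle=\frac{4mN}{4m^2-1}.$

*Proof.* Write $\kappa=\coth x$. The addition formula gives
$$\coth(x+y)\coth(x-y)=\frac{1-\tanh^2x\,\tanh^2y}{\tanh^2x-\tanh^2y}\equiv\kappa^2+y^2(\kappa^4-1)\pmod{y^4}.$$
Since $y^4=u^2=0$, the total $L$-class of (5) is
$$(x\kappa)^{2k}(x^2-u)\big(\kappa^2+u(\kappa^4-1)\big)
=x^{2k+2}\kappa^{2k+2}-u\,x^{2k}\kappa^{2k+2}+u\,x^{2k+2}\kappa^{2k}(\kappa^4-1).$$

By (4), its value on $[\widehat Z]$ is $N$ times the sum of the coefficients of $x^{2k+2}$ and $ux^{2k}$. The contributions of the first two terms cancel. What remains is $N$ times the coefficient of $x^{-2}$ in $\kappa^{2k}(\kappa^4-1)$.

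Since $\kappa'=1-\kappa^2$,
$$\kappa^{2k}(\kappa^4-1)=-\frac{d}{dx}\Big(\frac{\kappa^{2k+1}}{2k+1}+\frac{\kappa^{2k+3}}{2k+3}\Big).$$
Every positive odd power of $\kappa$ has residue 1 at $x=0$. Indeed, $\kappa$ does, and $\kappa^{2j+1}-\kappa^{2j-1}=-\kappa^{2j-1}\kappa'$ is a derivative for $j\ge1$. The required coefficient is therefore
$$\frac1{2k+1}+\frac1{2k+3}=\frac{4m}{4m^2-1}.\qquad∎$$

## 6. Proof of Theorem A

We use three classical results. Here $B_2=\frac16,\ B_4=-\frac1{30},\dots$ are the Bernoulli numbers.

- **Hirzebruch [H].** The signature of a closed oriented smooth $4m$-manifold equals its $L_m$-number. The coefficient of $p_m$ in $L_m$ is
$$h_m=\frac{2^{2m}(2^{2m-1}-1)|B_{2m}|}{(2m)!}.$$
- **Kervaire–Milnor [KM], with results of Smale and Adams.** For $m\ge2$, the group $\Theta_{4m-1}$ is finite abelian and classifies homotopy spheres up to oriented diffeomorphism. It has a cyclic subgroup $bP_{4m}$ whose order, up to a power of 2, is $(2^{2m-1}-1)$ times the numerator of $|B_{2m}|/4m$. The quotient by this subgroup is a subquotient of $\pi^s_{4m-1}$.
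- **Bang–Zsigmondy.** For every integer $j>1$ other than 6, there is a prime modulo which 2 has multiplicative order exactly $j$.

Let $d$ be the order of $\Sigma_a$. The boundary connected sum of $d$ copies of $Z$ has the standard sphere as its boundary. Attach a disk to obtain a closed smooth manifold $M$.

By Lemma 5, $M$ has signature zero. Each Pontryagin number of $M$ involving only $p_1,\dots,p_{m-1}$ is $d$ times the corresponding number of $\hat p$. The signature theorem and Lemma 6 give
$$0=\frac{4mNd}{4m^2-1}+h_m\Big(\langle p_m(M),[M]\rangle-d\langle\hat p_m,[\widehat Z]\rangle\Big).$$
The expression in parentheses is an integer, so
$$\frac{4mNd}{(2m-1)(2m+1)}\in h_m\mathbb Z. \tag{6}$$

Let $\ell>2m+1$ be prime, and let $\nu_\ell$ be the $\ell$-adic valuation. By Lemma 3, $\ell$ does not divide $N$. It also does not divide $4m$ or $2m\pm1$. Hence (6) yields
$$\nu_\ell(d)\ge\nu_\ell(h_m)=\nu_\ell\big((2^{2m-1}-1)B_{2m}\big)=\nu_\ell(|bP_{4m}|).$$

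Since $4m-1<2\ell-3$, the stem $\pi^s_{4m-1}$ has no $\ell$-torsion. The right side therefore equals $\nu_\ell(|\Theta_{4m-1}|)$.

Thus $\langle\Sigma_a\rangle$ contains the entire Sylow $\ell$-subgroup of $\Theta_{4m-1}$ for every prime $\ell>2m+1$. By Corollary 4, every element of the sum of these subgroups admits $\sec>0$. This is the first assertion of Theorem A.

For the second, choose a prime $\ell$ modulo which 2 has order $2m-1$. Both $2$ and $2m-1$ divide $\ell-1$, so
$$\ell\ge4m-1>2m+1.$$
Since $\ell$ divides $2^{2m-1}-1$, the group $\Theta_{4m-1}$ has a subgroup of order $\ell$. All its elements admit $\sec>0$.

Two elements of $\Theta_{4m-1}$ are diffeomorphic only if they are equal or opposite. This subgroup therefore contains $(\ell-1)/2\ge2m-1$ pairwise non-diffeomorphic exotic spheres. ∎

## 7. Dimensions 7 and 11

In these dimensions the Eells–Kuiper invariant [EK] is an injective homomorphism $\mu:\Theta_n\to\mathbb Q/\mathbb Z$. It can be computed from the spin coboundary $Z$, which gives the exact order of $\Sigma_a$.

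**Dimension 7.** Here $N=1$ and $p_1=4v+2u$, so $p_1^2=32$. Thus
$$\mu(\partial Z)=\frac{p_1^2-4\operatorname{sign}Z}{2^7\cdot7}=\frac1{28}.$$
So $\Sigma_a$ generates $\Theta_7\cong\mathbb Z/28$. This recovers positive curvature on all homotopy 7-spheres, for which I claim no priority.

**Dimension 11.** Here $N=|\pi_6(S^3)|=12$, $p_1=6v+2u$ and $p_2=15v^2+6uv$. Hence $p_1p_2=156N$ and $p_1^3=432N$, and
$$\mu(\partial Z)=\frac{4p_1p_2-3p_1^3-24\operatorname{sign}Z}{2^{11}\cdot3\cdot31}=-\frac{21}{496}.$$
So all 496 elements of the index two subgroup of $\Theta_{11}\cong\mathbb Z/992$ admit positive sectional curvature.

As a check on Lemma 6, in this dimension $\hat p_3=24N$. The explicit polynomial $L_3=(62p_3-13p_1p_2+2p_1^3)/945$ then gives $12N/35$, as the lemma predicts.

## References

[B] A. Besse, *Einstein Manifolds*, Springer, 1987.

[DP] C. Durán and T. Püttmann, *A minimal Brieskorn 5-sphere in the Gromoll–Meyer sphere and its applications*, arXiv, 2006.

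[EK] J. Eells and N. Kuiper, *An invariant for certain smooth manifolds*, Ann. Mat. Pura Appl. 60 (1962).

[H] F. Hirzebruch, *Topological Methods in Algebraic Geometry*, Springer, 1966.

[KM] M. Kervaire and J. Milnor, *Groups of homotopy spheres I*, Ann. of Math. 77 (1963).

[S] J.-P. Serre, *Homologie singulière des espaces fibrés*, Ann. of Math. 54 (1951); *Groupes d'homotopie et classes de groupes abéliens*, Ann. of Math. 58 (1953).

[Z] W. Ziller, *Examples of Riemannian manifolds with non-negative sectional curvature*, Surveys in Differential Geometry XI (2007).
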